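\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\negl}{\mathrm{negl}}

\begin{document}

\title{Cutoff for Transposition Shuffles with Non-uniform Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study shuffles in which the rate of exchanging two cards depends both on their positions and on the cards themselves, and whose equilibrium gives a deck $\sigma$ probability proportional to $\prod_i W(i,\sigma(i))$. We prove that every reversible shuffle of this kind whose rates are comparable up to a constant factor has a total variation cutoff, from every initial deck. The cutoff occurs after order $n\log n$ transpositions, with a window of at most order $n\log\log n$. No symmetry, smoothness or high-temperature assumption is made. In particular, the Metropolis algorithm has a cutoff for every bounded cost matrix, including the Mallows models with Spearman's footrule and rank correlation in their macroscopic scaling. These chains can be negatively curved. The main step is a variance inequality for the law of the deck at a finite time, which takes the place of non-negative curvature in the entropic approach to cutoff.
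\end{abstract}

\begin{quotation}\noindent
Keywords and phrases:\\
\textsc{Mixing time; Cutoff phenomenon; Metropolis algorithm; Mallows model; Entropy}
\end{quotation}

\section{Introduction}

Record the order of a deck of $n$ cards by a permutation $\sigma\in S_n$, with $\sigma(i)$ the card in position $i$, and write $\sigma^{ij}$ for the deck obtained by exchanging the cards in positions $i$ and $j$. Diaconis and Shahshahani \cite{DS} showed that uniformly random exchanges mix the deck abruptly after $\frac12 n\log n$ steps. Their proof uses the fact that all transpositions are equally likely, and much later work asks how far this symmetry can be relaxed. Bate, Connor and Matheau-Raven \cite{BCM} proved cutoff for one-sided transposition shuffles by finding all of their eigenvalues. Further solvable families are treated in \cite{NY,AN}, and adjacent transpositions in \cite{Lacoin,Defant}. For recent general results on the related exclusion process see \cite{HKS}.

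All of these shuffles are random walks on a group and converge to the uniform distribution. When transpositions are used for sampling, the target is usually not uniform. Mallows models \cite{Mukherjee,Zhong} and conditional permutation tests \cite{BWBS} lead to measures
\begin{equation}\label{eq:mu}
\mu(\sigma)\ \propto\ \prod_{i=1}^n W(i,\sigma(i)),\qquad W(i,y)>0,
\end{equation}
and the standard sampler proposes a transposition and accepts it by the Metropolis rule. The move now depends on the current deck, so Fourier analysis on $S_n$ is not available. Cutoff is known for the Ewens measure \cite{Jiang}, which is invariant under conjugation and whose Metropolis chain was diagonalised by Diaconis and Hanlon \cite{DH}. For the Mallows models based on Spearman's distances, Zhong \cite{Zhong} proved that the Metropolis chain needs at least order $n\log n$ steps. We know of no earlier cutoff theorem for these models.

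In this paper we allow the exchange rates and the equilibrium to be non-uniform at the same time.

\begin{defn}\label{def:shuffle}
Let $K\ge1$. A \emph{$K$-weighted transposition shuffle} is a continuous-time Markov chain $(X_t)$ on $S_n$ with generator
\[
Lg(\sigma)=\frac1n\sum_{i<j}c_{ij}(\sigma)\bigl(g(\sigma^{ij})-g(\sigma)\bigr),
\]
such that
\begin{enumerate}
\item $c_{ij}(\sigma)=c_{ji}(\sigma)\in[K^{-1},K]$, and it depends on $\sigma$ only through $\sigma(i)$ and $\sigma(j)$;
\item the chain is reversible with respect to a measure $\mu$ of the form \eqref{eq:mu}.
\end{enumerate}
\end{defn}

The shuffle makes order $n$ transpositions per unit of time. Fix an initial deck $\sigma_0$, and write
\[
P_t=e^{tL},\qquad \nu_t=P_t(\sigma_0,\cdot),\qquad f_t=\nu_t/\mu,\qquad d(t)=\|\nu_t-\mu\|_{\mathrm{TV}}.
\]

\begin{defn}
A sequence of chains with distances $d_n$ has a \emph{cutoff} at time $t_n$ with \emph{window} $w_n=o(t_n)$ if, for some constant $C$, we have $d_n(t_n-Cw_n)\to1$ and $d_n(t_n+Cw_n)\to0$.
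\end{defn}

Our main result is that every shuffle in Definition~\ref{def:shuffle} has a cutoff.

\begin{thm}\label{thm:main}
For each $K$ there are constants $C$ and $n_0$ with the following property. For every $K$-weighted transposition shuffle on $n\ge n_0$ cards, and every initial deck, there is a time $t_*$ with $\frac1{2K}\log n\le t_*\le C\log n$ such that
\[
d(t_*)\ \ge\ 1-\frac1{\log n}\qquad\text{and}\qquad d(t_*+C\log\log n)\ \le\ \frac1{\log n}.
\]
Hence every sequence of $K$-weighted shuffles has a cutoff with window $\log\log n$, both from any sequence of initial decks and for the worst-case distance.
\end{thm}

The constant $K$ is arbitrary, and the rates for different $n$ need not be related. The theorem does not give a closed formula for $t_*$. It locates $t_*$, up to the window, as the time at which the relative entropy of $\nu_t$ falls to $1$. It also does not cover rates whose ratios are unbounded in $n$, such as those of the unbiased shuffle in \cite{BCM}.

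The proof rests on two inequalities. Write $\cE(g,h)=-\mu[hLg]$ and $\Ent_\mu(f)=\mu[f\log f]-\mu[f]\log\mu[f]$, and put
\[
\Gamma(g,h)(\sigma)=\frac1{2n}\sum_{i<j}c_{ij}(\sigma)\bigl(g(\sigma^{ij})-g(\sigma)\bigr)\bigl(h(\sigma^{ij})-h(\sigma)\bigr),\qquad \Gamma(g)=\Gamma(g,g).
\]
Throughout, $C$ denotes a positive constant depending only on $K$, which may change from line to line. Subscripts indicate further dependence.

\begin{thm}\label{thm:mlsi}
For all $n\ge2$ and $f>0$ we have $\Ent_\mu(f)\le C\,\cE(f,\log f)$.
\end{thm}

\begin{thm}\label{thm:var}
For large $n$, all $t\le(\log n)^2$ and all $h$ with $\|h\|_\infty\le n^2$,
\[
\Var_{\nu_t}(h)\ \le\ (\log n)^{C}\,\nu_t[\Gamma(h)]+1 .
\]
\end{thm}

Theorem~\ref{thm:mlsi} is a modified log-Sobolev inequality of optimal order. For uniform random transpositions it is due to Gao and Quastel \cite{GQ} and Goel \cite{Goel}. Like them we use the martingale recursion of Lee and Yau \cite{LY}, to which we add a coupling that handles the weights.

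The route from such inequalities to cutoff is not ours. Salez \cite{Salez,Salez2} showed that cutoff follows from bounds on the variance of $\log f_t$, and Pedrotti and Salez \cite{PS} combined this with the modified log-Sobolev inequality. In those works the variance bound comes from non-negative curvature, which fails here (Example~\ref{ex:curv}). Our main contribution is to prove Theorem~\ref{thm:var} without it.

The idea is as follows. In equilibrium, the \emph{average} of the Bochner expression $L\Gamma(g)-2\Gamma(g,Lg)$ is positive \cite{BCDP}. This remains true on subsystems of bounded size, which we average as in \cite{Knabe,Caputo}. After a short time $f_t$ is almost constant on almost all such subsystems, although $\nu_t$ is still far from $\mu$. Negative curvature can therefore act only through a sparse set of transpositions. We then show that the gradient of $P_uh$ cannot concentrate on any sparse set.

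Section~\ref{sec:upper} proves Theorem~\ref{thm:mlsi} and the upper bounds in Theorem~\ref{thm:main}, and Section~\ref{sec:lower} gives the lower bound. Section~\ref{sec:metropolis} applies the result to Metropolis shuffles. Theorem~\ref{thm:var} is proved in the Appendix.

\section{Upper Bound}\label{sec:upper}

\subsection{Entropy Analysis}

In this subsection we use only the product form \eqref{eq:mu} and the following consequence of reversibility:
\begin{equation}\label{eq:ratio}
K^{-2}\le \mu(\sigma^{ij})/\mu(\sigma)\le K^2 .
\end{equation}
Both properties survive conditioning on the cards in some positions. For $f>0$ put
\[
\Psi(a,b)=(a-b)\log(a/b),\qquad \cD(f)=\sum_{i<j}\mu\bigl[\Psi(f(\sigma),f(\sigma^{ij}))\bigr].
\]
Then $\cD(f)\le 2Kn\,\cE(f,\log f)$. The function $\Psi$ is convex, and $\Psi(a,b)\ge4(\sqrt a-\sqrt b)^2$.

A \emph{cell} is a pair $(i,y)$, and $\sigma$ \emph{contains} it if $\sigma(i)=y$. A \emph{line} is the set of cells with a given position, or with a given card. Condition on $\sigma$ containing a set $\omega$ of $k$ cells. A line missing $\omega$ then has $n-k$ available cells, and by \eqref{eq:ratio} each has conditional probability between $K^{-2}/(n-k)$ and $K^2/(n-k)$. Let $F_i(y)=\mu[f\mid\sigma(i)=y]$, regarded as a function on $S_n$ through $y=\sigma(i)$.

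\begin{lemma}\label{lem:marginal}
We have $\sum_i\Var_\mu(\sqrt{F_i})\le C\,\cD(f)/n$.
\end{lemma}

\begin{proof}
Let $\phi=\sqrt f$ and $N(\omega)=\mu[\phi^2\mid\omega]^{1/2}$. Take distinct cells $z,z'$ on a common line, both available given $\omega$, and let $\ell$ be the other line through $z$. A deck $\sigma$ containing $\omega$ and $z'$ has one cell on $\ell$. Transposing this cell with $z'$ gives a deck $\sigma^*$ containing $\omega$ and $z$, and $\sigma\mapsto\sigma^*$ is a bijection.

Let $p'$ be the law of the cell of $\sigma$ on $\ell$ when $\sigma\sim\mu(\cdot\mid\omega,z')$, and let $p$ be its law when $\sigma^*\sim\mu(\cdot\mid\omega,z)$. By \eqref{eq:mu}, the conditional law of $\sigma$ given this cell is the same in the two cases. The triangle inequality and \eqref{eq:ratio} therefore give
\begin{equation}\label{eq:rec}
|N(\omega,z)-N(\omega,z')|\le G+\Bigl|\,\|N(\omega,z',\cdot)\|_{L^2(p)}-\|N(\omega,z',\cdot)\|_{L^2(p')}\Bigr|,
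\end{equation}
where $G^2=K^4\mu[(\phi(\sigma)-\phi(\sigma^*))^2\mid\omega,z']$.

Let $m=n-|\omega|-1$ and $\alpha=K^{-2}/2$. Couple a sample from $p$ with a sample from $p'$ as follows. With probability $\alpha$ both are the same uniformly chosen available cell of $\ell$. Otherwise they are independent, with laws $(p-\alpha/m)/(1-\alpha)$ and $(p'-\alpha/m)/(1-\alpha)$. The last term of \eqref{eq:rec} is at most the $L^2$ norm, under this coupling, of the difference between the two values of $N(\omega,z',\cdot)$.

We iterate this construction. Choose a uniform position, and let $z_0,z_0'$ be independent samples of the cell of $\sigma\sim\mu$ in that position. Given $z_k\ne z_k'$, draw $(z_{k+1},z_{k+1}')$ from the coupling with $\omega=\{z'_0,\dots,z'_{k-1}\}$, $z=z_k$ and $z'=z_k'$. Stop when the two cells agree. Let $G_k$ be the value of $G$ at stage $k$, and set $G_k=0$ after stopping. By Minkowski's inequality,
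\begin{equation}\label{eq:mink}
\|N(z_0)-N(z'_0)\|_2\le\sum_{k\le n-2}\|G_k\|_2 .
\end{equation}

Put $\theta=1-K^{-4}/2$, so that $p'-\alpha/m\le\theta p'$. A sequence which has not stopped by stage $k$ has probability at most
\[
\frac{\theta^k}n\,\mu(\sigma\text{ contains }z'_0,\dots,z'_k)\prod_{l=0}^k q_l(z_l).
\]
Here $q_l$ is a probability distribution, determined by the earlier stages, with all values at most $2K^2/(n-l)$.

Multiply by $G_k^2$ and sum, with the sum over $\sigma$ on the outside. For fixed $\sigma$, the cell $z_{l+1}'$ is determined injectively by $z_l$. So the two cells transposed in $G_k$ are determined injectively by $z_{k-1}$ and $z_k$ (by the initial position and $z_0$ when $k=0$). It follows that
\[
\|G_k\|_2^2\le\frac{C\theta^k}{(n-k)^2}\sum_{i<j}\mu\bigl[(\phi(\sigma^{ij})-\phi(\sigma))^2\bigr]\le\frac{C\theta^k}{(n-k)^2}\,\cD(f).
\]
The right side of \eqref{eq:mink} is thus at most $C\cD(f)^{1/2}/n$. The square of the left side equals $\frac2n\sum_i\Var_\mu(\sqrt{F_i})$.
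\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mlsi}]
Assume $\mu[f]=1$, and let $p_i(y)=\mu(\sigma(i)=y)$. We first show that
\begin{equation}\label{eq:entmarg}
\sum_i\Ent_\mu(F_i)=\sum_{i,y}p_i(y)\bigl(F_i\log F_i-F_i+1\bigr)(y)\le\frac Cn\,\cD(f).
\end{equation}
When $F_i(y)\le4K^8$, the bracket is at most $C(\sqrt{F_i(y)}-1)^2$. Since $\mu[(\sqrt{F_i}-1)^2]\le2\Var_\mu(\sqrt{F_i})$, Lemma~\ref{lem:marginal} controls these terms.

When $F_i(y)>4K^8$, convexity gives
\[
\sum_{\sigma:\sigma(i)=y}\ \sum_{j\neq i}\mu(\sigma)\Psi(f(\sigma),f(\sigma^{ij}))\ge(n-1)p_i(y)\,\Psi(F_i(y),b),
\]
where $b$ is the corresponding average of $f(\sigma^{ij})$. Each deck occurs at most once as $\sigma^{ij}$, so $b\le K^2/((n-1)p_i(y))\le2K^4$. Hence $\Psi(F_i(y),b)\ge\frac14F_i(y)\log F_i(y)$. Summing over $i$ and $y$ completes the proof of \eqref{eq:entmarg}.

Let $a_n$ be the best constant in $\Ent_\mu(f)\le a_n\cD(f)$ over all measures on $S_n$ satisfying \eqref{eq:mu} and \eqref{eq:ratio}, with $a_1=0$. Decompose the entropy by conditioning on $\sigma(i)$, and average over $i$. By \eqref{eq:entmarg},
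\[
a_n\le\frac{n-2}n\,a_{n-1}+\frac C{n^2}.
\]
Thus $n(n-1)a_n\le(n-1)(n-2)a_{n-1}+C$, and so $a_n\le C/n$.
\end{proof}

Let $H(t)=\Ent_\mu(f_t)$, so that $-H'(t)=\cE(f_t,\log f_t)$. By \eqref{eq:ratio} we have $H(0)\le Cn\log n$. Theorem~\ref{thm:mlsi} and Pinsker's inequality give
\begin{equation}\label{eq:decay}
H(t+u)\le e^{-u/C}H(t),\qquad 2d(t)^2\le H(t).
\end{equation}
In particular $d(C\log n)\le1/n$. Linearising Theorem~\ref{thm:mlsi} also shows that every $K$-weighted shuffle, on any number of cards, has spectral gap at least some $\lambda=\lambda(K)>0$.

\subsection{Upper Bound Analysis}

We now show that mixing is completed soon after it begins. The first lemma is a version of an estimate in \cite{Salez}.

\begin{lemma}\label{lem:lip}
For large $n$ and $1\le t\le(\log n)^2$ we have $|\log f_t(\sigma^{ij})-\log f_t(\sigma)|\le6\log n$. Consequently $\|\log f_t\|_\infty\le n^2$.
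\end{lemma}

\begin{proof}
Write $P_t=\sum_k\pi_kQ^k$, where $(\pi_k)$ is the Poisson law with mean $K(n-1)t/2$ and $Q$ is a transition matrix with $Q(\sigma,\sigma^{ij})\ge n^{-3}$. Any deck can be reached in at most $n$ transpositions, so $\nu_t(\sigma)\ge\exp(-Cn\log^2n)$. Since $\sum_{k>n^2}\pi_k\le e^{-n^2}$, the terms with $k\le n^2$ give at least half of $\nu_t(\sigma)$. Appending one step to each of them shows that $\nu_t(\sigma^{ij})\ge n^{-5}\nu_t(\sigma)$. Now use \eqref{eq:ratio}. The last claim holds because $f_t$ takes values on both sides of $1$.
\end{proof}

\begin{lemma}\label{lem:window}
Let $n$ be large and $1\le t\le(\log n)^2-1$. If $d(t)\le1-1/\log n$, then $d(t+C\log\log n)\le1/\log n$.
\end{lemma}

\begin{proof}
Put $\varepsilon=1/\log n$ and let $u\in[t,t+1]$. Since $d(u)\ge(1-\varepsilon/2)\,\nu_u(f_u\ge2/\varepsilon)$, we have $\nu_u(f_u<2/\varepsilon)\ge\varepsilon/2$. The mean of $\log f_u$ under $\nu_u$ is $H(u)$, so Chebyshev's inequality gives
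\[
H(u)\le\log(2/\varepsilon)+\bigl(2\Var_{\nu_u}(\log f_u)/\varepsilon\bigr)^{1/2}.
\]
The inequality $\max(a,b)\log^2(a/b)\le(1+|\log(a/b)|)\Psi(a,b)$ and Lemma~\ref{lem:lip} show that
\[
\nu_u[\Gamma(\log f_u)]\le C\log n\;\cE(f_u,\log f_u).
\]
Apply Theorem~\ref{thm:var} with $h=\log f_u$. We obtain $H(u)^2\le R\,(1-H'(u))$, where $R=(\log n)^C\geq1$.

If $H(t+1)^2>2R$, then $-H'\ge H^2/(2R)$ throughout $[t,t+1]$, and hence $1/H(t+1)\ge1/(2R)$. So in either case $H(t+1)\le2R$, and \eqref{eq:decay} completes the proof.
\end{proof}

\section{Lower Bound}\label{sec:lower}

The lower bound comes from cards which have not moved. We construct the shuffle as follows. Each pair of positions receives \emph{proposals} at the times of an independent Poisson process of rate $K/n$. A proposal carries an independent mark, uniform on $[0,K]$, and the two cards are exchanged if the mark is at most the current value of $c_{ij}$.

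\begin{lemma}\label{lem:lower}
At time $t=\frac1{2K}\log n$ we have $d(t)\ge1-Cn^{-1/2}$.
\end{lemma}

\begin{proof}
A given position is involved in no proposal by time $t$ with probability $p=e^{-K(n-1)t/n}\ge n^{-1/2}$. For two given positions the joint probability is $p^2e^{Kt/n}$. By Chebyshev's inequality, $X_t$ agrees with $\sigma_0$ in at least $\sqrt n/2$ positions with probability at least $1-Cn^{-1/2}$. Under $\mu$ the expected number of agreements is at most $K^2$, so the same event has probability at most $2K^2n^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t_*$ be the first time at which $d(t_*)=1-1/\log n$. Lemma~\ref{lem:lower} and \eqref{eq:decay} give the stated bounds on $t_*$, and Lemma~\ref{lem:window} gives the bound on $d(t_*+C\log\log n)$. For the worst-case distance, take the largest $t_*$ over all initial decks. Finally, $H(t_*)>1$ by Pinsker's inequality, and the proof of Lemma~\ref{lem:window} shows that $H$ falls below $1$ within the window.
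\end{proof}

\section{Metropolis Shuffles}\label{sec:metropolis}

Let $U$ be a real $n\times n$ cost matrix, and let $\mu(\sigma)\propto\exp(-\sum_iU(i,\sigma(i)))$. The \emph{Metropolis shuffle} with symmetric proposal weights $p_{ij}$ has rates
\[
c_{ij}(\sigma)=p_{ij}\min\{1,\mu(\sigma^{ij})/\mu(\sigma)\}.
\]

\begin{corollary}\label{cor:met}
Fix $B\ge1$, and suppose that $|U(i,y)|\le B$ and $B^{-1}\le p_{ij}\le B$. Then the Metropolis shuffle has a cutoff from every initial deck, after order $n\log n$ proposals and with a window of at most order $n\log\log n$ proposals.
\end{corollary}

\begin{proof}
The shuffle is $K$-weighted with $K=Be^{4B}$, and makes order $n$ proposals per unit of time.
\end{proof}

The choices $U(i,y)=\beta|i-y|/n$ and $U(i,y)=\beta(i-y)^2/n^2$ give the Mallows models for Spearman's footrule and rank correlation. Corollary~\ref{cor:met} applies for every fixed $\beta$, and matches the order of Zhong's lower bound \cite{Zhong}. The proposals may come from any biased one-sided shuffle of \cite{BCM} whose weight function satisfies $w(j)\asymp j$. By the comparison theorem of Chen and Saloff-Coste \cite{CS}, the worst-case cutoff also holds for the lazy discrete-time chains.

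The next example shows that non-negative curvature already fails for very simple weights.

\begin{example}\label{ex:curv}
Let $n$ be even, $p_{ij}=1$ and $0<\theta<1$. Put $W(i,y)=1$ if $i$ and $y$ lie in the same half of $\{1,\dots,n\}$, and $W(i,y)=\theta$ otherwise. Let $g$ be the transposition distance from the identity, and let $\Lambda(\sigma)$ be the total jump rate. Then $\Gamma(g)=\Lambda/2$, and $Lg=\Lambda+O(1/n)$ at the identity and its neighbours. From the identity, exchanges between the two halves occur at total rate $n\theta^2/4$, and each raises $\Lambda$ by $1-\theta^2+O(1/n)$. So at the identity
\[
L\Gamma(g)-2\Gamma(g,Lg)=-\tfrac12L\Lambda+O(1)=-\tfrac18n\theta^2(1-\theta^2)+O(1).
\]
Since $\Gamma(g)$ has order $n$, the Bakry--\'Emery curvature is negative and bounded away from zero.
\end{example}

It would be interesting to find an explicit formula for $t_*$, and to allow zero weights. Zero weights give the chains on permutations with restricted positions studied in \cite{DGH,DJM}.

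\section*{Appendix: Variance Analysis}

Here we prove Theorem~\ref{thm:var}. Fix $t$ and $h$ as in its statement. For $u\le t$ put
\[
g_u=P_{t-u}h,\qquad x_{ij}(u,\sigma)=g_u(\sigma^{ij})-g_u(\sigma),\qquad\gamma(u)=\E\,\Gamma(g_u)(X_u).
\]
The process $g_u(X_u)$ is a martingale, so
\begin{equation}\label{eq:varid}
\Var_{\nu_t}(h)=2\int_0^t\gamma(u)\,du .
\end{equation}
We must therefore show that $\gamma(u)$ is never much larger than $\gamma(t)=\nu_t[\Gamma(h)]$.

We write $\negl$ for a quantity which is smaller than every negative power of $n$, uniformly once the auxiliary constants have been fixed. Since $|x_{ij}|\le2n^2$, events of negligible probability contribute only $\negl$ to the expectations below. We write $\E_{v,\sigma}$ for the chain started from $\sigma$ at time $v$, and $(\cF_u)$ for the filtration of the proposals.

Proposals with mark at most $\kappa=1/K$ are always accepted, and we call them \emph{free swaps}. They occur at rate $\kappa/n$ for each pair of positions. We use two standard tools.
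\begin{itemize}
\item Mecke's formula \cite[Theorem 4.1]{LP}: the expected sum of a non-negative functional over the free swaps equals $\frac\kappa n\sum_{i<j}\int\E^{(v,i,j)}[\,\cdot\,]\,dv$. Here $\E^{(v,i,j)}$ means that a free swap of $i$ and $j$ is inserted at time $v$.
\item Freedman's inequality \cite{Freedman}, in continuous time: a martingale with jumps at most $b$ and predictable quadratic variation at most $V$ moves by more than $a$ with probability at most $2\exp(-a^2/(2V+2ab))$.
\end{itemize}

Define the average gradient at a position $i$, and at a card $y$, by
\[
A_i(u,\sigma)=\frac1n\sum_{j\ne i}|x_{ij}(u,\sigma)|,\qquad A^y(u,\sigma)=A_{\sigma^{-1}(y)}(u,\sigma).
\]
Then $\sum_iA_i^2\le\frac1n\sum_{i\neq j}x_{ij}^2\le4K\,\Gamma(g_u)$. For distinct $i,j,l$ we have $(\sigma^{il})^{lj}=(\sigma^{ij})^{il}$, and hence
\begin{equation}\label{eq:square}
x_{ij}(\sigma)=x_{il}(\sigma)+x_{lj}(\sigma^{il})-x_{il}(\sigma^{ij}).
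\end{equation}

Next compare $-\partial_ux_{ij}(\sigma)=Lg_u(\sigma^{ij})-Lg_u(\sigma)$ with $Lx_{ij}(\sigma)$. Their difference is
\[
\frac1n\sum_e\bigl(c_{e'}(\sigma^{ij})-c_e(\sigma)\bigr)x_{e'}(\sigma^{ij}),
\]
where $e'$ is the image of the pair $e$ under $(i\,j)$. Pairs disjoint from $\{i,j\}$ contribute nothing. Dynkin's formula gives, for $v\le v'\le t$,
\begin{equation}\label{eq:grad}
|x_{ij}(v,\sigma)|\le\E_{v,\sigma}\Bigl[|x_{ij}(v',X_{v'})|+K\int_v^{v'}(A_i+A_j)(u,X_u^{ij})\,du\Bigr].
\end{equation}
In particular, by Gronwall's inequality, $P_u$ increases Lipschitz constants by a factor of at most $e^{2Ku}$.

\subsection*{Flatness of the density}

By \eqref{eq:decay} we may choose $s_0=C\log\log n$ so that $H(s_0)\le n/\log n$. Call a deck $\sigma$ \emph{$(m,\varepsilon)$-flat at time $s$} if all but a fraction $\varepsilon$ of the sets $S$ of $m$ positions satisfy
\[
f_s(\sigma')\ge(1-\varepsilon)f_s(\sigma)\quad\text{for every $\sigma'$ which agrees with $\sigma$ outside $S$.}
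\]

\begin{lemma}\label{lem:flat}
Fix $m\geq2$ and $\varepsilon\in(0,1)$. For $s\ge s_0+1$, the probability that $X_s$ is not $(m,\varepsilon)$-flat at time $s$ is negligible.
\end{lemma}

\begin{proof}
We first show that for each fixed $\delta>0$ and all $s\ge s_0$,
\begin{equation}\label{eq:tail}
\nu_s(f_s>e^{\delta n})=\negl .
\end{equation}
By Lemma~\ref{lem:lip} and \eqref{eq:grad}, the martingale $(P_{s_0-u}\log f_{s_0})(X_u)$ has jumps at most $(\log n)^C$. It jumps at rate at most $Kn$, and its mean is $H(s_0)=o(n)$. Freedman's inequality gives \eqref{eq:tail} at $s=s_0$. For later times, write $f_{s_0}\le M+f_{s_0}\ind(f_{s_0}>M)$ and apply $P_{s-s_0}$. This gives $\nu_s(f_s>2M)\le2\nu_{s_0}(f_{s_0}>M)$, and \eqref{eq:tail} follows.

Fix $\tau\in(0,1]$ with $e^{Km\tau}(1-\varepsilon)\le1-\varepsilon/2$, and put $F=f_{s-\tau}$. By reversibility, $f_s(\sigma)=\E_{0,\sigma}F(X_\tau)$.

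Suppose that $\sigma$ is not flat. Then there are a permutation $\pi\in S_m$ and a set $\mathcal I$ of at least $\varepsilon\binom nm/m!$ tuples $I$ of $m$ distinct positions such that $f_s(\sigma\pi_I)<(1-\varepsilon)f_s(\sigma)$. Here $\pi_I$ denotes $\pi$ acting on $I$. Let $\pi$ have $r$ cycles, and write it as a product of $m-r$ transpositions. These form a forest with $r$ components.

Let $R_I$ be the event that the proposals involving $I$ during $[0,\tau]$ are exactly these transpositions, in order, and that all of them are free swaps. Its probability does not depend on $I$ and has order $n^{r-m}$. So $N=\sum_{I\in\mathcal I}\ind(R_I)$ has mean of order $n^r$.

On $R_I$, the tuple $I$ is a union of $r$ components of the graph of proposals. Adding one proposal therefore changes $N$ by at most $C_mn^{r-1}$. Apply Freedman's inequality to the martingale $\E[N\mid\cF_u]$. The event $B_\sigma=\{N<(1-\varepsilon/4)\E N\}$ has probability at most $e^{-2\delta n}$, for some $\delta=\delta(K,m,\varepsilon)>0$.

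The law of $X_\tau$ started from $\sigma$ and conditioned on $R_I$ equals its law started from $\sigma\pi_I$ and conditioned on no proposal involving $I$. The latter event has probability at least $e^{-Km\tau}$. Hence
\[
\E_{0,\sigma}[F(X_\tau)N]\le e^{Km\tau}(1-\varepsilon)f_s(\sigma)\,\E N\le(1-\varepsilon/2)f_s(\sigma)\,\E N .
\]
This forces $\E_{0,\sigma}[F(X_\tau)\ind(B_\sigma)]\ge\frac\varepsilon4f_s(\sigma)$. Multiply by $\mu(\sigma)$, sum over the decks which are not flat, and split according to whether $F(X_\tau)\le e^{\delta n}$. Since $\mu$ is stationary, the probability in question is at most
\[
\frac4\varepsilon\Bigl(e^{-\delta n}+\nu_{s-\tau}(f_{s-\tau}>e^{\delta n})\Bigr)=\negl .\qedhere
\]
\end{proof}

\subsection*{The Bochner expression}

We shall also need the size of the gradient just after a swap, namely
\[
J(u)=\frac1n\,\E\sum_{i\ne j}A_i(u,X_u^{ij})^2 .
\]

\begin{lemma}\label{lem:bochner}
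\begin{enumerate}
\item[(a)] For all $s\le t$ we have $\gamma'(s)\ge J(s)/C-C\gamma(s)$.
\item[(b)] There is $C_1=C_1(K)$ with the following property. For each fixed $\beta>0$ and each $s\in[s_0+1,t]$, there are sets $\cB(\sigma)$ of at most $\beta n^2$ pairs such that
\[
\gamma'(s)\ge\frac\lambda4\gamma(s)-\frac{C_1}n\,\E\sum_{e\in\cB(X_s)}x_e(s,X_s)^2-\negl .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a pair $e$, let $L_eg=c_e(g(\sigma^e)-g(\sigma))$, and let $\Gamma_e$ be the corresponding part of $n\Gamma$. Thus $\Gamma_e(g_s)=\frac12c_ex_e^2$, which we abbreviate to $\Gamma_e$. Differentiating $\gamma$ gives $n^2\gamma'(s)=\sum_{e,e'}\nu_s[B_{e,e'}]$, where
\begin{align*}
B_{e,e'}&=L_{e'}\Gamma_e(g_s)-2\Gamma_e(g_s,L_{e'}g_s)\\
&=\tfrac12c_{e'}\bigl((c_ex_e^2)(\sigma^{e'})-c_ex_e^2\bigr)-c_ex_e\bigl((c_{e'}x_{e'})(\sigma^e)-c_{e'}x_{e'}\bigr).
\end{align*}
For disjoint pairs, $B_{e,e'}=\frac12c_ec_{e'}(x_e(\sigma^{e'})-x_e)^2\ge0$. For equal pairs, $0\le B_{e,e}\le4K\Gamma_e$. For pairs sharing one position, the inequality $ab\le a^2+b^2/4$ gives
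\[
B_{e,e'}+B_{e',e}\ge\frac{x_e(\sigma^{e'})^2+x_{e'}(\sigma^e)^2}{4K^2}-C(x_e^2+x_{e'}^2).
\]
Summing these bounds proves (a).

For (b), fix $m\ge4$ with $\lambda m\ge4K$. For a set $S$ of $m$ positions, let
\[
L_S=\sum_{e\subset S}L_e,\qquad\Gamma_S=\sum_{e\subset S}\Gamma_e,\qquad Z_S=\sum_{e\ne e'\subset S}B_{e,e'} .
\]
The bounds above show that $Z_S\ge-Cm\Gamma_S$ pointwise. Let $\bar\mu$ be $\mu$ conditioned on the cards outside $S$. Then $L_S/m$ is a $K$-weighted shuffle of $m$ cards with equilibrium $\bar\mu$, so it has spectral gap at least $\lambda$. Therefore
\[
\sum_{e,e'\subset S}\bar\mu[B_{e,e'}]=2\bar\mu[(L_Sg_s)^2]\ge2\lambda m\,\bar\mu[\Gamma_S].
\]
Removing the terms with $e=e'$ leaves $\bar\mu[Z_S]\ge\lambda m\,\bar\mu[\Gamma_S]$.

Let $f_*$ be the minimum of $f_s$ on the support of $\bar\mu$, and put $w_S=1-f_*/f_s$. Use the averaged bound on $Z_S$ for the constant $f_*$, and the pointwise bound for $f_s-f_*$. This gives
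\[
\nu_s[Z_S]\ge m\,\nu_s[(\lambda-Cw_S)\Gamma_S].
\]

Now sum over $S$. Two pairs sharing one position lie in $\binom{n-3}{m-3}$ sets. Disjoint pairs lie in no more sets than this, and contribute non-negative terms. A single pair lies in $\frac{n-2}{m-2}\binom{n-3}{m-3}$ sets. Writing $w_e$ for the average of $w_S$ over $S\supset e$, we obtain
\[
\gamma'(s)\ge\frac\lambda2\gamma(s)-\frac Cn\,\nu_s\Bigl[\sum_ew_e\Gamma_e\Bigr].
\]
At an $(m,\varepsilon)$-flat deck the average of the $w_e$ is at most $2\varepsilon$, so at most $\sqrt\varepsilon\,n^2$ pairs have $w_e>\sqrt\varepsilon$. Let $\cB(\sigma)$ consist of these pairs, and let it be empty at other decks. Choose $\varepsilon$ small and apply Lemma~\ref{lem:flat}.
\end{proof}

\subsection*{Gradients do not concentrate on sparse sets}

The next lemma shows that the average gradient at a position decays, apart from what is carried away by the cards leaving that position. Define
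\[
M_i(u,\sigma)=\frac1n\sum_{j\ne i}A_j(u,\sigma^{ij}),\qquad
M^y(u,\sigma)=\frac1n\sum_{j\ne i}A_i(u,\sigma^{ij})\quad\text{for }i=\sigma^{-1}(y).
\]

\begin{lemma}\label{lem:line}
Let $v\le v'\le t$, and let $\tau$ be the first free swap after time $v$ which involves position $i$. Then
\[
A_i(v,\sigma)\le(1+K(v'-v))\,\E_{v,\sigma}\Bigl[A_i(v',X_{v'})\ind(\tau>v')+4K\int_v^{\tau\wedge v'}M_i(u,X_u)\,du\Bigr].
\]
The same holds for $A^y$ and $M^y$, with $\tau$ the first free swap which involves card $y$.
\end{lemma}

\begin{proof}
For a card $y$ in position $j$ of $\sigma$, put $\xi(\sigma,y)=x_{ij}(\sigma)$, which is zero if $j=i$. Suppose $j\neq i$, and let $\rho=\sigma^{ij}$. Write $\hat c=c-\kappa\geq0$, and let $L^{(i)}$ be the generator with the free swaps involving $i$ removed, acting on the first argument of $\xi$. We claim that
\begin{equation}\label{eq:xi}
\begin{aligned}
Lg_u(\rho)-Lg_u(\sigma)={}&L^{(i)}\xi(\sigma,y)+\sum_{l\ne i,j}\frac{\hat c_{il}(\rho)}n\bigl(\xi(\sigma,\sigma(l))-\xi(\sigma,y)\bigr)\\
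&-\frac{\kappa(n-1)+c_{ij}(\rho)}n\,\xi(\sigma,y)+R(\sigma,y),
\end{aligned}
\end{equation}
where
\[
R(\sigma,y)=\frac1n\sum_{l\ne i,j}\Bigl[\bigl(c_{jl}(\rho)-c_{jl}(\sigma)-\hat c_{il}(\sigma)\bigr)x_{jl}(\rho)+c_{il}(\rho)\,x_{jl}(\sigma^{il})\Bigr].
\]
To check this, evaluate $n\bigl(Lg_u(\rho)-Lg_u(\sigma)-L^{(i)}\xi(\sigma,y)\bigr)$ one pair at a time.
\begin{itemize}
\item Pairs disjoint from $\{i,j\}$ give zero.
\item The pair $\{j,l\}$ gives $(c_{jl}(\rho)-c_{jl}(\sigma))x_{jl}(\rho)$.
\item The pair $\{i,l\}$ gives $c_{il}(\rho)x_{il}(\rho)-\kappa x_{il}(\sigma)-\hat c_{il}(\sigma)x_{jl}(\rho)$.
\item The pair $\{i,j\}$ gives $-(c_{ij}(\rho)+\kappa)\xi(\sigma,y)$.
\end{itemize}
Substituting for $x_{il}(\rho)$ from \eqref{eq:square} yields \eqref{eq:xi}. Note also that $\frac1n\sum_{y\neq\sigma(i)}|R(\sigma,y)|\le4KM_i(u,\sigma)$.

Apart from $R$, the right side of \eqref{eq:xi} is the generator of a killed Markov process $(X_u,Y_u)$. Its first coordinate is the shuffle, killed at time $\tau$. The card $Y_u$ jumps to each other card at rate at most $K/n$, suffers additional killing, and does not influence $X$. We also kill the process when $X_u(i)=Y_u$, since $\xi$ then vanishes.

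Start $Y_v$ uniformly. Given the path of $X$, the probability that the process is alive with $Y_u$ equal to a specified card is at most $(1+K(u-v))/n$. The left side of \eqref{eq:xi} equals $-\partial_u\xi$, so Dynkin's formula gives the first claim. The second follows by exchanging positions with cards, which preserves Definition~\ref{def:shuffle}.
\end{proof}

For the next two lemmas fix $s\ge s_0+1$, and put $\gamma^*=\max_{u\in[s,t]}\gamma(u)$. Lemma~\ref{lem:bochner}(a) gives
\begin{equation}\label{eq:J}
\int_s^{s'}J(u)\,du\le C(1+s'-s)\gamma^*\qquad(s\le s'\le t).
\end{equation}

Consider a predictable family of weights in $[0,1]$, indexed by positions, by cards, or by ordered pairs of positions. Call it \emph{$\eta$-sparse} if its average over the index is at most $\eta$ at all times, outside an event of negligible probability. By setting the weights to zero once this bound fails, we may assume that it always holds. Freedman's inequality gives the following counting bound.
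\begin{quote}
$(*)$ If $(\omega_{ij})$ is $\eta$-sparse, then the sum of $\omega_{ij}+\omega_{ji}$ over the free swaps $\{i,j\}$ in an interval of fixed length $\ell$ is at most $(1+\ell)\eta n$, outside an event of negligible probability.
\end{quote}

\begin{lemma}\label{lem:stars}
For all $\delta,T_0>0$ there are $\eta,T>0$ such that, if $s\le t-T$ and the weights $(r_i)$ and $(\omega_{ij})$ are $\eta$-sparse, then
\[
\Sigma:=\E\int_s^{s+T_0}\Bigl[\sum_ir_i(u)A_i(u,X_u)^2+\frac1n\sum_{i\ne j}\omega_{ij}(u)A_i(u,X_u^{ij})^2\Bigr]du\le\delta\gamma^*+\negl .
\]
\end{lemma}

\begin{proof}
Let $s_1=s+T_0+T_1$ and $s_2=s_1+T_2$. We shall choose $T_1$, then $T_2$, and finally $\eta$, and we set $T=s_2-s$. Constants written $C_{T_1}$ may also depend on $T_0$, but not on $T_2$.

\medskip\noindent\emph{Step 1: follow a card.}
By Mecke's formula, the second part of $\Sigma$ is $\kappa^{-1}$ times the expected sum, over free swaps in $[s,s+T_0]$ taken in both orders, of $\omega_{ij}$ times the value of $A_i^2$ just after the swap. In both parts of $\Sigma$, apply the card version of Lemma~\ref{lem:line} to the card in position $i$, with $v'=s_1$. The event $\{\tau>s_1\}$ has probability at most $e^{-\kappa T_1/2}$. So, by Cauchy--Schwarz, each term $A^y(u,X_u)^2$ is at most
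\[
C(1+T_0+T_1)^2e^{-\kappa T_1/2}\,\E\bigl[A^y(s_1,X_{s_1})^2\ind(\tau>s_1)\bigm|\cF_u\bigr]
+C_{T_1}\E\Bigl[\int_u^{\tau\wedge s_1}M^y(v,X_v)^2dv\Bigm|\cF_u\Bigr].
\]
Among the earlier free swaps of a given card, only the most recent can contribute at a given time $v$. Choosing $T_1$ large, we get
\[
\Sigma\le\frac\delta3\gamma^*+C_{T_1}\Sigma_1,\qquad\Sigma_1=\E\int_s^{s_1}\sum_yr^y(v)M^y(v,X_v)^2\,dv .
\]
Here $(1+T_0)r^y(v)$ is the time integral of the weights $r_i$ of the positions occupied so far by $y$, plus the weight $\omega$ of its most recent free swap. (The original weights are taken to be zero outside $[s,s+T_0]$.) By $(*)$, the family $(r^y)$ is $C\eta$-sparse.

\medskip\noindent\emph{Step 2: follow a position.}
If $\sigma(i)=y$, then $M^y(v,\sigma)=\frac1n\sum_jA_i(v,\sigma^{ij})$. Apply the position version of Lemma~\ref{lem:line} to each term, with $v'=s_2$. Let $\zeta$ be the first swap of any kind which involves $i$ after the starting time, and define
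\[
\Phi_i(v,\sigma)=\frac1n\sum_{j\ne i}\E_{v,\sigma^{ij}}\int_v^{\zeta\wedge s_2}M_i(u,X_u)\,du .
\]
Split the integral in Lemma~\ref{lem:line} at the successive swaps involving $i$. These occur at rate at most $K/n$ with each partner, so
\[
\frac1n\sum_{j\neq i}\E_{v,\sigma^{ij}}\int_v^{\tau\wedge s_2}M_i(u,X_u)\,du\le\Phi_i(v,\sigma)+\frac Kn\sum_{j\neq i}\E_{v,\sigma^{ij}}\int_v^{\tau\wedge s_2}\Phi_i(u,X_u)\,du .
\]
Square, sum, and use Mecke's formula to regard the initial swap $\{i,j\}$ as a free swap. Again only the most recent free swap of $i$ contributes at a given time. Therefore
\[
\Sigma_1\le C(1+T)^2e^{-\kappa T_2/2}\gamma^*+C_T\Sigma_2,\qquad\Sigma_2=\E\int_s^{s_2}\sum_ir'_i(v)\Phi_i(v,X_v)^2\,dv .
\]
Here $2r'_i(v)$ is the weight $r^y(v)$ of the card in position $i$, plus the value that this quantity had just before the most recent free swap of $i$. (We set $r^y=0$ outside $[s,s_1]$.) By $(*)$, the family $(r'_i)$ is $C_T\eta$-sparse. Choose $T_2$ so that the first term contributes at most $\delta\gamma^*/3$ to $\Sigma$. It remains to make $\Sigma_2$ small.

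\medskip\noindent\emph{Step 3: remove the intermediate visit.}
Expanding $M_i$ gives
\begin{equation}\label{eq:Phi}
\Phi_i(v,\sigma)=\frac1{n^2}\sum_{j,k\ne i}\int_v^{s_2}\E_{v,\sigma^{ij}}\bigl[\ind(\zeta>u)A_l(u,X_u^{il})\bigr]du,
\end{equation}
where $l$ is the position at time $u$ of the card which is in position $k$ at time $v$. In this expression the card $\sigma(j)$ moves to position $i$, waits there, and then moves to $l$. We use flatness to replace these two moves by one.

Call $(j,k)$ \emph{good} if $j\ne k$ and $f_v(\sigma^{jk})\ge f_v(\sigma)/2$. Write $\Phi_i=\Phi_i^{\rm good}+\Phi_i^{\rm bad}$ accordingly. By Lemma~\ref{lem:flat} with $m=2$, outside a negligible event at most $\eta n^2$ pairs are not good at $X_v$. On that event's complement, Cauchy--Schwarz gives
\[
(\Phi_i^{\rm bad})^2\le\frac{\eta T}{n^2}\sum_{j\neq i}\int_v^{s_2}\E_{v,\sigma^{ij}}\Bigl[\ind(\zeta>u)\sum_{l\neq i}A_l(u,X_u^{il})^2\Bigr]du .
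\]
Sum over $i$, integrate over $v$ and use Mecke's formula. Only the last swap of $i$ before time $u$ can contribute. By \eqref{eq:J}, the bad pairs therefore contribute at most $C_T\eta\gamma^*+\negl$ to $\Sigma_2$.

For a good pair, exchange the names of the cards $\sigma(j)$ and $\sigma(k)$ along the whole path. The renamed path $X'$ starts from $(\sigma^{jk})^{ij}$. On $\{\zeta>u\}$ we have $X'_u=X_u^{il}$, with card $\sigma(j)$ in position $l$. Renaming changes only the rates of swaps which involve these two cards. Those have total rate at most $2K$, and each changes by a factor of at most $K^2$. So the likelihood ratio of $X'$ with respect to the shuffle started from $(\sigma^{jk})^{ij}$ has second moment at most $C_T$. By Cauchy--Schwarz,
\[
\Phi_i^{\rm good}(v,\sigma)^2\le\frac{C_T}{n^2}\sum_{\substack{(j,k)\text{ good}\\ j,k\neq i}}\int_v^{s_2}\E_{v,(\sigma^{jk})^{ij}}\bigl[A^{\sigma(j)}(u,X_u)^2\bigr]du .
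\]

Let $\bar r_i(v,\sigma)=\E[r_i'(v)\mid X_v=\sigma]$. Change variables to $\rho=\sigma^{jk}$ and $y=\sigma(j)$. Then $\sigma=\rho^{\,j\leftarrow y}$, the deck obtained from $\rho$ by swapping card $y$ into position $j$. Goodness and \eqref{eq:ratio} give $\nu_v(\sigma)\le2K^2\nu_v(\rho)$. The good pairs therefore contribute at most
\[
\frac{C_T}n\sum_y\int_s^{s_2}\!du\int_s^u\!dv\sum_\rho\nu_v(\rho)\,\frac1n\sum_{i\ne j}\bar r_i(v,\rho^{\,j\leftarrow y})\,\E_{v,\rho^{ij}}\bigl[A^y(u,X_u)^2\bigr].
\]
By Mecke's formula this is at most
\[
\frac{C_T}n\int_s^{s_2}\sum_y\E\bigl[N_yA^y(u,X_u)^2\bigr]du,
\]
where $N_y$ is the sum of $\bar r_i(v,X_{v-}^{\,j\leftarrow y})$ over the free swaps $\{i,j\}$ at times $v\in[s,s_2]$, taken in both orders.

For each fixed $y$ these weights on pairs are $C_T\eta$-sparse. By $(*)$, we have $\max_yN_y\le C_T\eta n$ outside a negligible event. So the good pairs also contribute at most $C_T\eta\gamma^*+\negl$. Choosing $\eta$ small completes the proof.
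\end{proof}

We now pass from average gradients to individual pairs.

\begin{lemma}\label{lem:edges}
For every $\delta>0$ there are $\beta,T>0$ such that, if $s\le t-T$ and each $\cB(\sigma)$ is a set of at most $\beta n^2$ pairs, then
\[
\frac1n\,\E\sum_{e\in\cB(X_s)}x_e(s,X_s)^2\le\delta\gamma^*+\negl .
\]
\end{lemma}

\begin{proof}
Let $\cB=\cB(X_s)$. Expectations are conditional on $\cF_s$ until we take the final average. Call a position \emph{heavy} if it lies in more than $\sqrt\beta\,n$ pairs of $\cB$. There are at most $2\sqrt\beta\,n$ heavy positions. Orient each pair as $(i,j)$, with $j$ not heavy whenever this is possible. Then each $j$ has at most $2\sqrt\beta\,n$ in-neighbours.

Let $s'=s+T_0$ and $v\in[s,s']$. For $(i,j)\in\cB$, apply \eqref{eq:grad} on $[s,v]$, then average \eqref{eq:square} over $l$, and then apply \eqref{eq:grad} to the pair $\{l,j\}$ on $[v,s']$. This gives
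\begin{align*}
|x_{ij}(s,X_s)|\le{}&\E\Bigl[K\int_s^v(A_i+A_j)(u,X_u^{ij})\,du+2A_i(v,X_v)+2A_i(v,X_v^{ij})\Bigr]\\
&+\frac2n\sum_{l\ne i,j}\E^{(v,i,l)}\Bigl[|x_{lj}(s',X_{s'})|+K\int_v^{s'}(A_l+A_j)(u,X_u^{lj})\,du\Bigr].
\end{align*}
Average over $v\in[s,s']$, square, sum over $\cB$ and divide by $n$. The first line contributes at most $C_{T_0}$ times a quantity $\Sigma$ as in Lemma~\ref{lem:stars}. Its weights are $r_i=\mathrm{outdeg}(i)/n$ and the indicator of $\cB$ in either orientation, and they are $2\beta$-sparse.

For the second line, let $N_{lj}(u)$ count the free swaps in $(s,u]$ between $l$ and the in-neighbours of $j$. Under $\E^{(v,i,l)}$ with $v\le u$, this count is at least $1$ and has mean at most $1+2\kappa\sqrt\beta\,T_0$. Let $Z_{lj}\ge0$ be functionals of the path up to time $u$. Apply Cauchy--Schwarz with the weight $N_{lj}(u)$, and then Mecke's formula, to get
\[
\sum_{i:(i,j)\in\cB}\Bigl(\frac1{nT_0}\sum_{l\neq i,j}\int_s^u\E^{(v,i,l)}[Z_{lj}]\,dv\Bigr)^2
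\le\frac{1+2\kappa\sqrt\beta\,T_0}{\kappa T_0}\sum_{l\neq j}\E\bigl[Z_{lj}^2\,\ind(N_{lj}(u)\ge1)\bigr].
\]

Taking $Z_{lj}=|x_{lj}(s',X_{s'})|$ shows that the terminal term contributes at most $C(T_0^{-1}+\sqrt\beta)\gamma^*$. Taking $Z_{lj}=(A_l+A_j)(u,X_u^{lj})$ bounds the integral term by $C_{T_0}$ times quantities $\Sigma$, with weights $\ind(N_{lj}(u-)\ge1)$ in either orientation. These weights sum to at most $n\sum(r_i+r_l)$, the sum being over the free swaps $\{i,l\}$ in $[s,s']$. By $(*)$ they are $C_{T_0}\beta$-sparse.

Choose $T_0$ large, apply Lemma~\ref{lem:stars} with a sufficiently small value of its parameter $\delta$, and finally choose $\beta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
Take $\beta$ and $T$ from Lemma~\ref{lem:edges} with $\delta=\lambda/(8C_1)$. They depend only on $K$. By Lemma~\ref{lem:bochner}(a),
\begin{equation}\label{eq:crude}
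\gamma(u)\le e^{C(u'-u)}\gamma(u')\qquad(u\le u'\le t).
\end{equation}
If $t\le s_0+1$, this already gives $\gamma(u)\le(\log n)^C\gamma(t)$ for all $u\le t$.

Otherwise let $s$ maximise $\gamma$ on $[s_0+1,t]$, so that $\gamma^*=\gamma(s)$. If $s\le t-T$, then $\gamma'(s)\le0$, whereas Lemmas~\ref{lem:bochner}(b) and~\ref{lem:edges} give
\[
\gamma'(s)\ge\frac\lambda8\gamma(s)-\negl .
\]
So in this case $\gamma(s)$ is negligible. If $s>t-T$, then $\gamma(s)\le e^{CT}\gamma(t)$ by \eqref{eq:crude}.

Using \eqref{eq:crude} once more on $[0,s_0+1]$, we conclude that $\gamma(u)\le(\log n)^C\gamma(t)+\negl$ for every $u\le t$. Since $t\le(\log n)^2$, the theorem follows from \eqref{eq:varid}.
\end{proof}

\end{document}
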